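\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\par\noindent\textit{Proof of Claim.}}{\hfill$\diamond$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ran}{ran}

\title[Blow-Up for the Logarithmic Keller--Segel System]{Finite-Time Blow-Up for the Logarithmic Keller--Segel System above the Fujie--Senba Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\ge3$, be a smooth bounded domain. We study the Neumann problem for the chemotaxis system $u_t=\Delta u-\chi\nabla\cdot(u\nabla\log v)$, $\tau v_t=\Delta v-v+u$. Fujie and Senba proved boundedness for $\chi<n/(n-2)$ and large $\tau$, and proposed $n/(n-2)$ as the critical sensitivity. For every $\chi>n/(n-2)$ and all sufficiently large $\tau$, we construct smooth positive solutions which blow up in finite time. We also show that blow-up occurs for every $\tau>0$ when $\chi$ lies between the Sobolev and Joseph--Lundgren exponents. The solutions are asymptotically self-similar, and their profiles are desingularizations of a homogeneous steady state.
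\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many parabolic equations with a scaling symmetry have a homogeneous steady state which is singular at one point. Such a steady state is a backward self-similar solution, and it is natural to look for smooth self-similar solutions near it. To do so, one replaces the singular point by a smooth core at a small scale, and determines this scale by matching the core to the exterior solution. For the supercritical semilinear heat equation, profiles of this kind were obtained by Troy~\cite{Troy}, Budd--Qi~\cite{BQ}, and Collot--Rapha\"el--Szeftel~\cite{CRS}; see also Nguyen--Wang--Zhang~\cite{NWZ} for the classical parabolic-elliptic Keller--Segel system.

The core in these constructions is a regular steady state, and the matching succeeds because that steady state oscillates around the singular one. Both facts require a supercritical exponent. At and below the Sobolev exponent, the singular steady state may still exist, but no regular steady state is asymptotic to it. A different core is then needed.

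In this paper, we treat both situations for the Keller--Segel system with logarithmic sensitivity,
\begin{equation}\label{KS}
\left\{\begin{aligned}
u_t&=\Delta u-\chi\nabla\cdot(u\nabla\log v)&&\text{in }\Omega\times(0,T),\\
\tau v_t&=\Delta v-v+u&&\text{in }\Omega\times(0,T),\\
\partial_\nu u&=\partial_\nu v=0&&\text{on }\partial\Omega\times(0,T).
\end{aligned}\right.
\end{equation}
Here $\chi,\tau>0$, $u$ is a density of cells, and $v$ is the concentration of a signal which they produce. If $\log v$ is replaced by $v$, then radial solutions in dimensions $n\ge3$ can blow up for every $\chi$, by Winkler~\cite{W13}. The logarithm weakens the attraction where the signal is strong, and the basic question for \eqref{KS} is which values of $\chi$ allow blow-up.

For $\tau=1$, all solutions are global and bounded when $\chi<\sqrt{2/n}$, by Winkler~\cite{W11} and Fujie~\cite{F15}. Lankeit--Winkler~\cite{LW} constructed global generalized solutions for $\chi<n/(n-2)$ when $n\ge4$, and for $\chi<\sqrt8$ when $n=3$. In the parabolic-elliptic case $\tau=0$, Nagai--Senba~\cite{NS} found radial solutions which blow up when $\chi>2n/(n-2)$. In the opposite limit $\tau\to\infty$, the density becomes proportional to $v^\chi$, and after a change of time unit \eqref{KS} formally reduces to
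\[
v_t=\Delta v-v+\mathsf m\,\frac{v^\chi}{\int_\Omega v^\chi},\qquad \mathsf m=\int_\Omega u.
\]
Nonlocal equations of this type were studied by Hu--Yin~\cite{HY}. By perturbing from this limit, Fujie--Senba~\cite{FS} proved on convex domains that, if $\chi<n/(n-2)$, the solution with given initial data is global and bounded for all sufficiently large $\tau$. They proposed $n/(n-2)$ as the critical value. We prove that blow-up occurs for large $\tau$ in the whole range $\chi>n/(n-2)$.

At a singularity the term $-v$ is of lower order. Without it, the functions
\begin{equation}\label{ss}
u=(-t)^{-\alpha-1}U(y),\qquad v=(-t)^{-\alpha}V(y),\qquad y=x/\sqrt{-t},
\end{equation}
solve the system on $\R^n\times(-\infty,0)$ if and only if
\begin{equation}\label{profile}
\begin{aligned}
\Delta U-\chi\nabla\cdot(U\nabla\log V)&=\tfrac12y\cdot\nabla U+(\alpha+1)U,\\
\Delta V+U&=\tau\big(\tfrac12y\cdot\nabla V+\alpha V\big).
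\end{aligned}
\end{equation}
The system is invariant under $(u,v)\mapsto(cu,cv)$, so scaling does not determine $\alpha$. It has to be found together with $U$ and $V$. We write
\[
p_S=\frac{n+2}{n-2},\qquad
p_{JL}=\begin{cases}\infty,&n\le10,\\[2pt] 1+\dfrac4{n-4-2\sqrt{n-1}},&n\ge11,\end{cases}
\]
for the Sobolev and Joseph--Lundgren exponents.

\begin{theorem}[Finite-Time Blow-Up]\label{main}
Let $n\ge3$ and $\chi>n/(n-2)$. There exists $\tau^*=\tau^*(n,\chi)\ge0$ such that, for every $\tau>\tau^*$, the system \eqref{profile} has a smooth positive radial solution $(U,V)$, with some $\alpha>0$, for which the following holds.

For every smooth bounded domain $\Omega\subset\R^n$ and every $x_0\in\Omega$, there are $T>0$ and a smooth positive solution of \eqref{KS} on $\overline\Omega\times[0,T)$ with
\begin{equation}\label{twosided}
u\sim\big(|x-x_0|^2+T-t\big)^{-\alpha-1},\qquad v\sim\big(|x-x_0|^2+T-t\big)^{-\alpha}.
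\end{equation}
Here $\sim$ means that the ratio lies between two positive constants. As $t\nearrow T$,
\begin{equation}\label{convergence}
\begin{aligned}
(T-t)^{\alpha+1}u(x_0+y\sqrt{T-t},t)&\to U(y),\\
(T-t)^{\alpha}v(x_0+y\sqrt{T-t},t)&\to V(y)
\end{aligned}
\end{equation}
locally uniformly in $y$.

Moreover, if $p_S<\chi<p_{JL}$, then one can take $\tau^*=0$.
\end{theorem}

In three dimensions, blow-up therefore occurs for every $\chi>3$ when $\tau$ is large, and for every $\chi>5$ with no condition on $\tau$. The latter range includes the standard case $\tau=1$ and extends below the value $6$ obtained in~\cite{NS} for $\tau=0$. Multiplying a solution by a constant gives blow-up with any prescribed mass.

The singular steady state corresponds to $\alpha=1/(\chi-1)$. The profiles which we construct for large $\tau$ have a slightly larger exponent.

\begin{proposition}[The Blow-Up Exponent]\label{exponent}
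Let $n\ge3$ and $\chi>n/(n-2)$, and set $d=n-2\chi/(\chi-1)>0$. For large $\tau$, the profile in Theorem~\ref{main} can be chosen so that
\[
\alpha=\frac{1+\sigma}{\chi-1},\qquad \sigma>0,\qquad \sigma\to0\ \text{ as }\tau\to\infty.
\]
If $d<2$, which is always the case for $n=3,4$, then $\sigma\sim\tau^{-d/(d+2)}$.
\end{proposition}

Section~\ref{prelim} fixes terminology and notation. Section~\ref{slow} constructs the profiles for large $\tau$. Their core is close to $(b+|y|^2)^{-1/(\chi-1)}$, the shape familiar from the work of Bricmont--Kupiainen~\cite{BK} and Merle--Zaag~\cite{MZ} on the semilinear heat equation. In that setting $b$ grows without bound in self-similar time. Here the depletion of cells near the core holds it at a fixed value, which we find by equating an interior and an exterior solvability condition. Section~\ref{super} treats $p_S<\chi<p_{JL}$ by the matching scheme of~\cite{CRS}. For a system this scheme needs an additional transversality property, which we obtain from the Paley--Wiener theorem. Section~\ref{domain} shows that every profile is realized in every domain. Theorem~\ref{main} is the combination of Theorems~\ref{slowthm}, \ref{superthm}, and~\ref{localthm}.

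Our results do not determine the critical sensitivity for a fixed value of $\tau$. The initial data depend on $\tau$, and we make no claim about their stability. The restriction $n\ge3$ is forced by the condition $d>0$.

\section{Preliminaries}\label{prelim}

\subsection{Self-Similar Profiles}
We write $\la y\ra=(1+|y|^2)^{1/2}$.

\begin{definition}\label{defprofile}
A \emph{profile} is a triple $(\alpha,U,V)$, where $\alpha>0$ and $U,V$ are smooth positive radial solutions of \eqref{profile} on $\R^n$ such that
\[
U\sim\la y\ra^{-2\alpha-2},\qquad V\sim\la y\ra^{-2\alpha},\qquad |\nabla\log U|+|\nabla\log V|\lesssim\la y\ra^{-1}.
\]
\end{definition}

\subsection{The Singular Steady State}
Throughout, $n\ge3$, $\chi>n/(n-2)$, and
\[
m=\frac2{\chi-1},\qquad \beta=\frac\chi{\chi-1},\qquad d=n-2\beta=n-2-m,\qquad K=md.
\]
The left-hand side of the first equation in \eqref{profile} equals $\nabla\cdot\big(V^\chi\nabla(U/V^\chi)\big)$. Since $\chi m=m+2$, the triple
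\begin{equation}\label{singular}
\alpha_0=m/2,\qquad U_*=K|y|^{-m-2},\qquad V_*=|y|^{-m}
\end{equation}
makes both sides of both equations vanish away from the origin. Our assumption on $\chi$ is equivalent to $d>0$, that is, to the local integrability of $U_*$.

\subsection{Notation}
We write $f\lesssim g$ if $f\le Cg$, and $f\sim g$ if $f\lesssim g\lesssim f$. In Section~\ref{slow}, implicit constants depend only on $n$ and $\chi$, unless we state otherwise. In Section~\ref{super} they may also depend on $\tau$. In Section~\ref{domain} they may further depend on the profile, $\Omega$, and $x_0$.

Given a continuous function $c$ on $(0,\infty)$ which lies between two positive constants, set
\[
M_c(s)=\exp\int_1^s\frac{c(t)-t}{4t}\,dt .
\]
For bounded continuous $F$, define
\begin{equation}\label{defS}
\la F\ra_c=\frac{\int_0^\infty FM_c\,\frac{dt}t}{\int_0^\infty M_c\,\frac{dt}t},\qquad
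\mathcal S_cF(s)=\frac1{4M_c(s)}\int_0^s\big(F-\la F\ra_c\big)M_c\,\frac{dt}t .
\end{equation}
Then $g=\mathcal S_cF$ solves
\begin{equation}\label{linODE}
4sg'+(c-s)g=F-\la F\ra_c .
\end{equation}
The estimates we need for $\mathcal S_c$ are collected in Lemma~\ref{Slemma}.

\section{Construction of Profiles for Large $\tau$}\label{slow}

The main result of this section is Theorem~\ref{slowthm}. We set $\eps=1/\tau$, and $o(1)$ refers to the limit $\eps\to0$.

\subsection{The Approximate Core}
We regard radial functions as functions of $s=|y|^2$, so that $\Delta=4s\partial_s^2+2n\partial_s$ and $\frac12y\cdot\nabla=s\partial_s$. Substitute
\begin{equation}\label{subst}
\alpha=\frac{1+\sigma}{\chi-1},\qquad V=W^{-1/(\chi-1)},\qquad U=\frac{\tau}{\chi-1}\,hW^{-\beta},\qquad p=\frac{sW'}W .
\end{equation}
Using $\alpha+1=\beta(1+\sigma)-\sigma$, we find that \eqref{profile} becomes
\begin{align}
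\eps(4sW''+2nW')-sW'+(1+\sigma)W&=h+4\eps\beta pW',\label{Weq}\\
4sh''+(2n-4\beta p-s)h'&=\big(\beta(1+\sigma-p)-\sigma\big)h.\label{heq}
\end{align}
We seek a solution with $W\approx b+s$ and $h\approx b$, where $\eps\ll b\ll1$. The unknown functions will be $g=h'/h$ and $z=W''/W'$. Set
\[
\vartheta=\min\Big\{\frac12,\frac d4\Big\},\qquad \eta=|\log\eps|^{-2},\qquad b_-=\eps^{2/(2+\vartheta)},\qquad b_+=\eps^{1/3}.
\]

\begin{definition}
Let $\mathcal K$ be the set of $(g,z,\sigma,b)$, with $g,z\in C((0,\infty))$, such that
\[
|g(s)|\le\frac\eta{\eps+s},\qquad |z(s)|\le\frac\eta{\eps+s},\qquad |\sigma|\le\eta,\qquad b_-\le b\le b_+ .
\]
To an element of $\mathcal K$ we associate the functions
\begin{gather*}
Z=\exp\int_0^sz,\qquad W=b+\int_0^sZ,\qquad h=\big((1+\sigma)b+2n\eps\big)\exp\int_0^sg,\\
p=\frac{sZ}W,\qquad k=\frac hW-\frac{\eps Z}W\,(4sz+2n-4\beta p).
\end{gather*}
\end{definition}

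Note that \eqref{Weq} is equivalent to $k=1+\sigma-p$. On $\mathcal K$, both $b$ and $\eps/b$ are bounded by a positive power of $\eps$. All estimates below are uniform on $\mathcal K$.

\begin{lemma}\label{core}
Each of the functions $Z$, $h/b$, and $W/(b+s)$ lies between $(1-o(1))(1+s)^{-\eta}$ and $(1+o(1))(1+s)^\eta$. Moreover, for small $\eps$,
\[
0\le p\le1+\eta,\qquad \frac ZW\lesssim\frac1b,\qquad |k|\lesssim\Big(\frac b{b+s}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The integrals of $|g|$ and $|z|$ over $(0,s)$ are at most $\eta|\log\eps|+\eta\log(1+s)$. This gives the bounds on $Z$ and $h$, and those on $W$ follow by integration. For $t\le s$ we have $Z(t)\ge(t/s)^\eta Z(s)$. Hence $W\ge sZ/(1+\eta)$, which bounds $p$. Finally,
\[
\frac ZW\lesssim\frac{(1+s)^{2\eta}}{b+s},\qquad |k|\lesssim\frac{b(1+s)^{2\eta}}{b+s}.
\]
The remaining estimates follow from $b/(b+s)\le1/(1+s)$.
\end{proof}

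\subsection{The Exterior Problem}
When \eqref{Weq} holds, equation \eqref{heq} reads
\begin{equation}\label{geq}
4sg'+(c-s)g=\beta k-\sigma,\qquad\text{where } c=2n-4\beta p+4sg .
\end{equation}
By Lemma~\ref{core}, $\frac32d\le c\le2n+1$ for small $\eps$. This is where we use $\chi>n/(n-2)$. For an element of $\mathcal K$, define
\[
\hat\sigma=\beta\la k\ra_c,\qquad \hat g=\beta\,\mathcal S_ck .
\]
Integrating the definition of $M_c$ shows that
\begin{equation}\label{Mc}
M_c\ \text{ is a constant multiple of }\ s^{n/2}W^{-\beta}(h/b)\,e^{-s/4}.
\end{equation}

\begin{lemma}[Exterior Estimates]\label{extslow}
The following hold for small $\eps$.
\begin{itemize}
\item[(i)] $|\hat\sigma|\lesssim b^\vartheta$ and $|\hat g|\lesssim\min\{1,b^\vartheta/(b+s)\}$.
\item[(ii)] For each fixed $L$, $\hat g=\beta/(2n)+o(1)$ uniformly on $(0,L\eps]$.
\item[(iii)] There exists $\delta=\delta(n,\chi)>0$ such that $\hat\sigma\ge\big(\beta/(2n)+\delta\big)b$ whenever $b=b_+$.
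\end{itemize}
\end{lemma}

\begin{proof}
Since $\vartheta\le\frac12$ and $\vartheta<\frac38d$, part (i) follows from Lemmas~\ref{core} and~\ref{Slemma}.

On $(0,L\eps]$ we have $s/b=o(1)$. Thus $p=o(1)$, $c=2n+o(1)$, and $\beta k-\hat\sigma=\beta+o(1)$ there. Formula \eqref{defS} gives
\[
\hat g(s)=\frac14\int_0^s(\beta+o(1))\Big(\frac ts\Big)^{n/2+o(1)}\frac{dt}t=\frac\beta{2n}+o(1),
\]
which is (ii).

For (iii), take any sequence $\eps\to0$ and any corresponding elements of $\mathcal K$ with $b=b_+$. We have $|k-h/W|\lesssim\eps/b=o(b)$ uniformly in $s$, and the positive functions $h/(bW)$ tend to $1/s$ pointwise. The function in \eqref{Mc} tends to $s^{d/2}e^{-s/4}$ and is bounded by $Cs^{d/2}e^{-s/8}$. We apply Fatou's lemma to the numerator in \eqref{defS} and dominated convergence to the denominator. This yields
\[
\liminf\frac{\hat\sigma}b\ge\beta\,\frac{\int_0^\infty s^{d/2-2}e^{-s/4}\,ds}{\int_0^\infty s^{d/2-1}e^{-s/4}\,ds}
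=\begin{cases}\beta/(2d-4),&d>2,\\ \infty,&d\le2.\end{cases}
\]
Since $d<n$, the right-hand side exceeds $\beta/(2n)$.
\end{proof}

\subsection{The Interior Problem}
We have $(pZ)'=(1-p)Z^2/W+2pZ'$. Therefore the derivative of \eqref{Weq}, divided by $Z$, is
\begin{equation}\label{zeq}
4\eps sz'+\big(\eps(2n+4+4sz)-s\big)z=\frac{gh}Z+4\eps\beta(1-p)\frac ZW+8\eps\beta pz-\sigma .
\end{equation}
In the variable $s/\eps$, this is an equation of the form \eqref{linODE} for $\eps z$. Accordingly, set
\begin{gather*}
f=\frac{\hat gh}Z+4\eps\beta(1-p)\frac ZW+8\eps\beta pz,\\
\tilde f(x)=f(\eps x),\qquad \tilde c(x)=2n+4+4\eps x\,z(\eps x),
\end{gather*}
and define
\[
\tilde\sigma=\la\tilde f\ra_{\tilde c},\qquad \hat z(s)=\eps^{-1}\big(\mathcal S_{\tilde c}\tilde f\big)(s/\eps).
\]
Note that $f$ contains $\hat g$ and not $g$.

\begin{lemma}[Interior Estimates]\label{intslow}
For small $\eps$,
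\[
|\hat z|\lesssim\frac{b+\eps/b}{\eps+s}\qquad\text{and}\qquad
\tilde\sigma=(1+o(1))\Big(\frac{\beta b}{2n}+\frac{4\beta\eps}b\Big).
\]
\end{lemma}

\begin{proof}
Lemmas~\ref{core} and~\ref{extslow}(i) give
\[
\Big|\frac{\hat gh}Z\Big|\lesssim b(1+s)^{2\eta}|\hat g|\lesssim b,\qquad
\eps|1-p|\frac ZW\lesssim\frac\eps b,\qquad
\eps|pz|=\eps\frac ZW|sz|\lesssim\frac{\eta\eps}b .
\]
Hence $|f|\lesssim b+\eps/b$. Since $|\tilde c-2n-4|\le4\eta$, the bound on $\hat z$ follows from Lemma~\ref{Slemma} with exponent $0$.

For fixed $L$, Lemmas~\ref{core} and~\ref{extslow}(ii) show that
\[
\tilde f=(1+o(1))\Big(\frac{\beta b}{2n}+\frac{4\beta\eps}b\Big)\qquad\text{on }(0,L].
\]
By \eqref{Mbounds}, the probability measure defining $\la\cdot\ra_{\tilde c}$ gives mass $O(e^{-L/8})$ to $(L,\infty)$. We let $\eps\to0$ and then $L\to\infty$.
\end{proof}

\subsection{Matching the Two Solvability Conditions}
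The exterior problem requires $\sigma=\hat\sigma$ and the interior problem requires $\sigma=\tilde\sigma$. We now choose the scale $b$ so that these values agree.

\begin{theorem}\label{slowthm}
Let $n\ge3$ and $\chi>n/(n-2)$. For all sufficiently large $\tau$, there exists a profile.
\end{theorem}

\begin{proof}
We first compare the two values at the endpoints of the range of $b$.

\begin{claim}\label{signs}
For small $\eps$, we have $\tilde\sigma>\hat\sigma$ if $b=b_-$, and $\tilde\sigma<\hat\sigma$ if $b=b_+$.
\end{claim}
\begin{claimproof}
If $b=b_-$, then $\tilde\sigma\gtrsim\eps/b=b^{\vartheta/2}$, whereas $|\hat\sigma|\lesssim b^\vartheta$. If $b=b_+$, then $\eps/b=o(b)$, so $\tilde\sigma=(\beta/(2n)+o(1))b$. Lemma~\ref{extslow}(iii) gives the second inequality.
\end{claimproof}

Let $\hat b$ be the point of $[b_-,b_+]$ nearest to $b+\tilde\sigma-\hat\sigma$, and consider the map
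\[
(g,z,\sigma,b)\mapsto(\hat g,\hat z,\hat\sigma,\hat b).
\]
We have $b\ge\eps$ and $b^\vartheta+\eps/b=o(\eta)$. By Lemmas~\ref{extslow} and~\ref{intslow}, the map therefore sends $\mathcal K$ to itself when $\eps$ is small. Fix such an $\eps$. For the rest of the proof, constants may depend on it.

The set $\mathcal K$ is closed and convex in the topology of locally uniform convergence on $(0,\infty)$. The map is continuous by dominated convergence, using the bounds $|g|,|z|\le\eta/\eps$ and \eqref{Mbounds}. Equation \eqref{linODE} bounds $\hat g'$ and $\hat z'$ on compact subsets of $(0,\infty)$, so the image is relatively compact. The Schauder--Tychonoff theorem provides a fixed point.

At the fixed point, $\tilde\sigma>\hat\sigma$ would force $b=b_+$, and $\tilde\sigma<\hat\sigma$ would force $b=b_-$. Claim~\ref{signs} excludes both. Thus $\tilde\sigma=\hat\sigma=\sigma$, and \eqref{geq} and \eqref{zeq} hold. In particular $\sigma>0$, by Lemma~\ref{intslow}.

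By \eqref{zeq}, the difference of the two sides of \eqref{Weq} is constant. Its limit as $s\to0$ is $2n\eps+(1+\sigma)b-h(0)=0$. Hence \eqref{Weq} holds, so $k=1+\sigma-p$, and \eqref{geq} gives \eqref{heq}. The functions $U,V$ defined by \eqref{subst} are positive and locally Lipschitz on $\R^n$, and they solve \eqref{profile} away from the origin. They are therefore weak solutions on $\R^n$, and are smooth by elliptic regularity.

Finally, $k=O(s^{-1/2})$ as $s\to\infty$. By Lemma~\ref{Slemma},
\[
\frac{sW'}W=1+\sigma+O(s^{-1/2}),\qquad \frac{sh'}h=\sigma+O(s^{-1/2}).
\]
Thus $W\sim s^{1+\sigma}$ and $h\sim s^\sigma$ for large $s$, and the bounds in Definition~\ref{defprofile} follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exponent}]
For the profile just constructed, Lemma~\ref{intslow} gives $\sigma\sim b+\eps/b$. Hence $\sigma>0$ and $\sigma\to0$. Suppose that $d<2$. By Lemma~\ref{core}, $k\sim b/(b+s)$ for $s\le1$ and $|k|\lesssim b$ for $s\ge1$. Using \eqref{Mc} and
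\[
b\int_0^1s^{n/2-1}(b+s)^{-\beta-1}\,ds\sim b^{d/2},\qquad b=o(b^{d/2}),
\]
we obtain $\sigma=\beta\la k\ra_c\sim b^{d/2}$. It follows that $\eps/b\sim b^{d/2}$, and so $\sigma\sim\eps^{d/(d+2)}$.
\end{proof}

\section{Construction of Profiles above the Sobolev Exponent}\label{super}

In this section $\tau>0$ is arbitrary and $p_S<\chi<p_{JL}$. With $\kappa=\frac{n-2}2-m$, this condition on $\chi$ says that $\kappa>0$ and $\kappa^2<2d$. Set
\[
\gamma=-\kappa+i\omega,\qquad \omega=\sqrt{2d-\kappa^2}.
\]

\subsection{Reduction to a First-Order System}
Let $r=|y|$ and $s=r^2$, and let a dot denote $r\,d/dr$. For a positive radial solution of \eqref{profile} which is regular at the origin, set
\[
P=-\frac{\dot V}V,\qquad Q=\frac{r^2U}V,\qquad \mu=\frac1{r^nU(r)}\int_0^rU(t)t^{n-1}\,dt .
\]
Integrating the first equation of \eqref{profile} over a ball gives
\begin{equation}\label{defSflux}
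\frac{\dot U}U+\chi P=S,\qquad\text{where } S=r^2\Big(\frac12-\Big(\frac n2-\alpha-1\Big)\mu\Big).
\end{equation}
Thus $\mathbf x=(P,Q,\mu)$ solves
\begin{equation}\label{sys}
\begin{aligned}
\dot P&=P^2-(n-2)P+Q+\tfrac\tau2r^2(P-2\alpha),\\
\dot Q&=Q\big(2-(\chi-1)P+S\big),\\
\dot\mu&=1-(n-\chi P+S)\mu .
\end{aligned}
\end{equation}
Conversely, a solution of \eqref{sys} with $Q>0$ on an interval determines a positive radial solution of \eqref{profile} there, up to a common constant factor. The steady state \eqref{singular} corresponds to $\alpha=\alpha_0$ and the constant solution $\mathbf x_*=(m,K,1/d)$.

We linearize at $(\mathbf x_*,\alpha_0)$ and include the variation of $\alpha$ among the unknowns. The vector $X=(\delta P,\delta Q,\delta\mu,\delta\alpha)$ then satisfies
\begin{equation}\label{lin}
2s\frac{dX}{ds}=(\mathbf A+s\Lambda)X,\qquad
\mathbf A=\begin{pmatrix}A&0\\0&0\end{pmatrix},\qquad
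A=\begin{pmatrix}-2\kappa&1&0\\-2d&0&0\\ \chi/d&0&-d\end{pmatrix},
\end{equation}
where, with $f_1=(1,0,0,0)$ and $f_2=(0,-Kd,1,0)$,
\[
\Lambda X=\frac\tau2(\delta P-2\delta\alpha)f_1+\frac12\Big(\delta\mu-\frac{2\delta\alpha}{d^2}\Big)f_2 .
\]
The eigenvalues of $A$ are $\gamma$, $\bar\gamma$, and $-d$, and $d=2\kappa+m>\kappa$. The matrix $\Lambda$ is diagonalizable, with eigenvalues $\frac\tau2,\frac12,0,0$. For $X\in\ker\Lambda$ one computes
\[
\mathbf AX=(\delta Q-4\kappa\,\delta\alpha)f_1+\frac{2(\chi-1)}d\,\delta\alpha\,f_2 .
\]
Consequently,
\begin{equation}\label{bij}
\mathbf A\ \text{ maps }\ker\Lambda\text{ bijectively onto }\ran\Lambda .
\end{equation}

\subsection{Interior Solutions}
Adjoin the equation $\dot s=2s$ to \eqref{sys}. For each $\alpha$, the point $(\mathbf x_*,0)$ is then a hyperbolic equilibrium with a one-dimensional unstable manifold. This manifold is the graph of a solution $\mathbf x_\alpha(r)$ which is analytic in $(r^2,\alpha)$. Since $\mathbf x_{\alpha_0}=\mathbf x_*$, this solution exists on $[0,1]$ for $\alpha$ near $\alpha_0$. The function
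\[
X_0=\big(\partial_\alpha\mathbf x_\alpha|_{\alpha=\alpha_0},1\big)
\]
solves \eqref{lin} and is analytic at $s=0$. It is therefore entire in $s$.

For $a>0$, let $\mathbf x_{int}(r;a,\alpha)$ come from the regular solution of \eqref{profile} with $V(0)=1$ and $U(0)=a^{-2}$.

\begin{lemma}[Interior Solutions]\label{interior}
There is a complex solution $(\Phi,0)$ of \eqref{lin} with $\Phi=O(r^{-\kappa})$ as $r\to0$, whose real and imaginary parts are linearly independent, such that the following holds. For $(a,\alpha)$ near $(0,\alpha_0)$, the solution $\mathbf x_{int}$ exists on $(0,1]$, depends continuously on $(a,\alpha)$, and satisfies
\[
\mathbf x_{int}(1;a,\alpha)=\mathbf x_\alpha(1)+\re\big(a^{-\gamma}\Phi(1)\big)+o(a^\kappa)\qquad\text{as }(a,\alpha)\to(0,\alpha_0).
\]
\end{lemma}

\begin{proof}
The functions $a^2U(a\,\cdot)$ and $V(a\,\cdot)$ solve \eqref{profile} with both right-hand sides multiplied by $a^2$. Their radial initial value problem is a system of Volterra equations depending smoothly on $a^2$ and $\alpha$. At $a=0$ it reduces to
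\[
U=V^\chi,\qquad \Delta V+V^\chi=0,\qquad V(0)=1 .
\]
Let $\mathbf x^0$ be the corresponding triple. Since $\chi>p_S$, this solution is positive and $(P^0,Q^0)\to(m,K)$ as $r\to\infty$; see Joseph--Lundgren~\cite{JL}. The equation for $\mu$ then gives $\mu^0\to1/d$. The pair $(P^0,Q^0)$ is a nonconstant orbit of a planar system which converges to a focus with eigenvalues $\gamma,\bar\gamma$. As $d>\kappa$, it follows that
\[
\mathbf x^0(r)=\mathbf x_*+\re(r^\gamma\mathbf e)+o(r^{-\kappa})\qquad\text{as }r\to\infty,
\]
where $\mathbf e\ne0$ and $A\mathbf e=\gamma\mathbf e$.

The linearization of \eqref{sys} along $\mathbf x_\alpha$ has matrix $A+O(r^2)$. By Gronwall's inequality, its propagator satisfies
\[
|R_\alpha(r,t)|\lesssim(r/t)^{-\kappa}\qquad\text{for }0<t\le r\le1 .
\]
Hence $t\partial_t\big(R_\alpha(r,t)t^\gamma\mathbf e\big)=O(r^{-\kappa}t^2)$. The limit
\[
\Phi_\alpha(r)=\lim_{t\to0}R_\alpha(r,t)t^\gamma\mathbf e=r^\gamma\big(\mathbf e+O(r^2)\big)
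\]
thus exists uniformly in $\alpha$. Set $\Phi=\Phi_{\alpha_0}$. Its real and imaginary parts are independent because $\mathbf e$ and $\bar{\mathbf e}$ are.

Let $\mathbf y=\mathbf x_{int}-\mathbf x_\alpha$, and fix a large number $L$. As $a\to0$,
\[
\mathbf y(La)\to\mathbf x^0(L)-\mathbf x_*=\re(L^\gamma\mathbf e)+L^{-\kappa}\mathbf r_L,
\]
where $\mathbf r_L\to0$ as $L\to\infty$. For $La\le r\le1$, and as long as $|\mathbf y|\le1$,
\[
\mathbf y(r)=R_\alpha(r,La)\mathbf y(La)+\int_{La}^rR_\alpha(r,t)\,O(|\mathbf y|^2)\,\frac{dt}t .
\]
The supremum $N$ of $(t/a)^\kappa|\mathbf y(t)|$ over $[La,r]$ therefore satisfies $N\le C+CL^{-\kappa}N^2$, with $C$ independent of $L$. For large $L$, a continuity argument gives $N\le2C$ up to $r=1$. The integral at $r=1$ is then $O(L^{-\kappa}a^\kappa)$, and
\[
\limsup_{(a,\alpha)\to(0,\alpha_0)}a^{-\kappa}\big|\mathbf y(1)-\re\big(a^{-\gamma}\Phi(1)\big)\big|\lesssim|\mathbf r_L|+L^{-\kappa}.
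\]
Letting $L\to\infty$ proves the lemma.
\end{proof}

\subsection{Exterior Solutions}

\begin{lemma}[Exterior Solutions]\label{exterior}
For $(\alpha,q)$ near $(\alpha_0,0)$, there is a smooth family of solutions $\mathbf x_{ext}(r;\alpha,q)$ of \eqref{sys} on $[1,\infty)$ with $\mathbf x_{ext}(\cdot\,;\alpha_0,0)=\mathbf x_*$ and
\begin{equation}\label{tails}
\dot V/V=-2\alpha+O(r^{-2}),\qquad \dot U/U=-2\alpha-2+O(r^{-2}),\qquad Q\to Ke^q .
\end{equation}
The derivatives of $(\mathbf x_{ext},\alpha)$ with respect to $\alpha$ and $q$ at $(\alpha_0,0)$ solve \eqref{lin}, and they converge to a basis of $\ker\Lambda$ as $r\to\infty$.
\end{lemma}

\begin{proof}
For $\alpha$ near $\alpha_0$, we can use $S$ in place of $\mu$ as an unknown. It satisfies
\[
\dot S=-S^2-(n-2-\chi P)S+\tfrac12r^2(S-\chi P+2\alpha+2).
\]
In terms of $Y=(P-2\alpha,\ S-\chi P+2\alpha+2)$, the system becomes
\[
\dot Y=\frac{r^2}2JY+G(Y,Q,\alpha),\qquad \dot Q=Q(Y_1+Y_2),\qquad J=\begin{pmatrix}\tau&0\\-\chi\tau&1\end{pmatrix},
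\]
where $G$ is a polynomial with $G(0,K,\alpha_0)=0$. We solve
\[
Y(r)=-\int_r^\infty e^{-J(t^2-r^2)/4}G(Y,Q,\alpha)\,\frac{dt}t,\qquad
Q(r)=K\exp\Big(q-\int_r^\infty(Y_1+Y_2)\frac{dt}t\Big)
\]
for $Y$ in the space of continuous functions with norm $\sup_{r\ge r_1}r^2|Y|$. The eigenvalues of $J$ are positive, so the first integral is bounded by $Cr^{-2}\sup|G|$. At $(Y,\alpha,q)=(0,\alpha_0,0)$, its derivative with respect to $Y$ thus has norm $O(r_1^{-2})$. For large $r_1$, the implicit function theorem gives a smooth family of solutions. It extends to $[1,r_1]$ by continuous dependence, and it satisfies \eqref{tails}.

For the derivatives of the family, $\delta Y=O(r^{-2})$ and $\delta Q\to K\delta q$. In particular $\delta S=-\frac d2r^2(\delta\mu-2\delta\alpha/d^2)$ is bounded. Hence $X\to(2\delta\alpha,K\delta q,2\delta\alpha/d^2,\delta\alpha)$, and these vectors fill out $\ker\Lambda$.
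\end{proof}

\subsection{Transversality}
Let $\mathcal E$ be the two-dimensional space of solutions of \eqref{lin} given by Lemma~\ref{exterior}. Let $\mathsf T:\R^2\to\R^3$ be the derivative at $(\alpha_0,0)$ of
\[
(\alpha,q)\mapsto\mathbf x_{ext}(1;\alpha,q)-\mathbf x_\alpha(1).
\]

\begin{lemma}[Transversality]\label{transverse}
The map $\mathsf T$ is injective, and its range is not the plane spanned by the real and imaginary parts of $\Phi(1)$.
\end{lemma}

\begin{proof}
Choose an inner product on $\R^4$ for which $\Lambda$ is symmetric. Since $\Lambda\ge0$, differentiating $|X|^2$ along rays in the complex $s$-plane shows that an entire solution of \eqref{lin} obeys
\begin{equation}\label{type}
|X(s)|\lesssim(1+|s|)^Ce^{C\max\{\re s,0\}}.
\end{equation}

If $\mathsf T$ is not injective, then $X_0\in\mathcal E$, so $X_0$ is bounded on the positive real axis. By \eqref{type} and the Phragm\'en--Lindel\"of principle in the first and fourth quadrants, $X_0$ is a polynomial. It is then constant, and $\mathbf AX_0=\Lambda X_0=0$. This contradicts \eqref{bij}.

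For the second assertion, consider the adjoint equation $2s\Psi'=-\Psi(\mathbf A+s\Lambda)$ for a row vector $\Psi$. The Frobenius method gives a solution $\Psi=s^{d/2}H(s)$, where $H$ is entire, $H(0)\ne0$, and
\begin{equation}\label{Heq}
2sH'+H(d+\mathbf A)+sH\Lambda=0 .
\end{equation}
Indeed, $d+\mathbf A$ is singular and $2j+d+\mathbf A$ is invertible for $j\ge1$. The product of $\Psi$ with any solution of \eqref{lin} is constant. Letting $s\to0$ and using $d>\kappa$, we see that $\Psi$ annihilates $X_0$ and the real and imaginary parts of $(\Phi,0)$. Suppose that the second assertion fails. Then $\mathcal E$ lies in the span of these three solutions, so $\Psi$ annihilates $\mathcal E$.

\begin{claim}
There is a row-vector-valued distribution $\nu$, with compact support in $(0,\infty)$, such that $H(s)=\int e^{-\lambda s}\,d\nu(\lambda)$.
\end{claim}
\begin{claimproof}
By Lemma~\ref{exterior}, the restriction of $\Psi(s)$ to $\ker\Lambda$ is $o(|\Psi(s)|)$ as $s\to+\infty$. Hence, for some $\delta>0$, we have $(|\Psi|^2)'\le-2\delta|\Psi|^2$ for large real $s$. Thus $e^{\delta s}H$ is bounded on the positive real axis. As in \eqref{type},
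\[
|H(s)|\lesssim(1+|s|)^Ce^{C\max\{-\re s,0\}}.
\]
The Phragm\'en--Lindel\"of principle shows that $e^{\delta s}H$ has polynomial growth in the right half-plane. The Paley--Wiener--Schwartz theorem~\cite[Theorem 7.3.1]{Ho} now gives $\nu$, supported in $[\delta,C]$.
\end{claimproof}

Equation \eqref{Heq} becomes $\big(\nu(\Lambda-2\lambda)\big)'+\nu(d+\mathbf A)=0$. Testing against $\lambda^{\zeta-d/2}$, we find that the entire function $N(\zeta)=\int\lambda^{\zeta-d/2}\,d\nu$ satisfies
\begin{equation}\label{rec}
N(\zeta)(2\zeta+\mathbf A)=(\zeta-d/2)\,N(\zeta-1)\Lambda .
\end{equation}
At $\zeta=0$, this shows that $N(0)$ vanishes on $\mathbf A(\ker\Lambda)$. By \eqref{bij}, $N(0)\Lambda=0$.

Suppose that $N(j-1)\Lambda=0$ for an integer $j\ge1$. Then $N(j)(2j+\mathbf A)=0$. If $2j\ne d$, this gives $N(j)=0$. If $2j=d$, differentiating \eqref{rec} also gives $2N(j)=-N'(j)(d+\mathbf A)$. In that case $N(j)$ lies in both the kernel and the range of multiplication by $d+\mathbf A$. Since $\mathbf A$ has distinct eigenvalues, again $N(j)=0$.

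By induction, the compactly supported distribution $\lambda^{1-d/2}\nu$ annihilates all polynomials. Hence $\nu=0$, which contradicts $H(0)\ne0$.
\end{proof}

\subsection{Matching Interior and Exterior Solutions}

\begin{theorem}\label{superthm}
Let $n\ge3$, $p_S<\chi<p_{JL}$, and $\tau>0$. There is a sequence of profiles $(\alpha_j,U_j,V_j)$ with $\alpha_j\to1/(\chi-1)$ and $U_j(0)/V_j(0)\to\infty$.
\end{theorem}

\begin{proof}
For $(\xi,\varphi)\in\R^2\times\R$ and a large integer $j$, set
\[
a=e^{-(\varphi+2\pi j)/\omega},\qquad (\alpha-\alpha_0,q)=a^\kappa\xi .
\]
Then $a^{-\gamma}=a^\kappa e^{i\varphi}$. By Lemmas~\ref{interior} and~\ref{exterior},
\[
a^{-\kappa}\big(\mathbf x_{ext}(1;\alpha,q)-\mathbf x_{int}(1;a,\alpha)\big)\to\mathsf T\xi-\re\big(e^{i\varphi}\Phi(1)\big)
\]
as $j\to\infty$, locally uniformly in $(\xi,\varphi)$. Let $\ell$ be a real linear form with kernel $\ran\mathsf T$. Lemma~\ref{transverse} gives $\ell(\Phi(1))\ne0$, so $\varphi\mapsto\re\big(e^{i\varphi}\ell(\Phi(1))\big)$ has a simple zero. Since $\mathsf T$ is injective, the limiting map has a nondegenerate zero.

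By Brouwer degree, the left-hand side has a zero near this one for every large $j$. The interior and exterior solutions then form a single solution of \eqref{sys} on $(0,\infty)$. It is regular at the origin and satisfies \eqref{tails}, so it defines a profile.
\end{proof}

\section{Blow-Up Solutions in Bounded Domains}\label{domain}

We now restore the term $-v$ and the boundary conditions. As in~\cite{CRS}, the profile may have finitely many unstable directions, and we remove these by the choice of initial data. No information on their number is needed.

\begin{theorem}\label{localthm}
Let $\tau>0$, and let $(\alpha,U,V)$ be a profile. For every smooth bounded domain $\Omega\subset\R^n$ and every $x_0\in\Omega$, there are $T>0$ and a smooth positive solution of \eqref{KS} on $\overline\Omega\times[0,T)$ which satisfies \eqref{twosided} and \eqref{convergence}.
\end{theorem}

Fix $\delta>0$ with $B_{4\delta}(x_0)\subset\Omega$. For large $R$, set $\lambda=\delta/R$ and $\Omega_R=\lambda^{-1}(\Omega-x_0)$. We work on $\Omega_R\times[-1,0)$, where the term $-v$ becomes $-\lambda^2v$. The function $w=(\log u,\log v)$ must solve
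\begin{equation}\label{logsys}
\partial_tw=D\Delta w+\mathcal N(w)-(0,\lambda^2/\tau),\qquad \partial_\nu w=0,
\end{equation}
where
\[
D=\begin{pmatrix}1&-\chi\\0&1/\tau\end{pmatrix},\qquad
\mathcal N(w)=\begin{pmatrix}|\nabla w_1|^2-\chi\nabla w_1\cdot\nabla w_2\\ \big(|\nabla w_2|^2+e^{w_1-w_2}\big)/\tau\end{pmatrix}.
\]
Let $w^s$ be the logarithm of the self-similar solution \eqref{ss}, and let $\rho=(|x|^2-t)^{1/2}$. The linearization at $w^s$ is
\[
\mathcal L\phi=\partial_t\phi-D\Delta\phi-B\cdot\nabla\phi-C\phi,\qquad |B|\lesssim\rho^{-1},\quad |C|\lesssim\rho^{-2}.
\]
The equation $\mathcal L\phi=0$ is invariant under parabolic dilations.

For $0<\theta<\frac12$, set $\varpi=(-t)^{\theta/2-1/4}\rho^{1/2}$ and
\[
\|\phi\|_{\mathcal X}=\sup\Big(\frac{|\phi|+\rho|\nabla\phi|}\varpi+\frac{|\phi|}{\la x\ra^{1/2}}\Big),\qquad
\|f\|_{\mathcal Y}=\sup\frac{\rho\sqrt{-t}\,|f|}\varpi .
\]
The suprema are over $\R^n\times[-1,0)$ or $\overline{\Omega_R}\times[-1,0)$, according to context. The spaces $\mathcal X$ and $\mathcal Y$ consist of functions with finite norm for which $\phi$, $\nabla\phi$, and $f$ are continuous.

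\subsection{The Linearized Equation on $\R^n$}

\begin{lemma}\label{inverse}
There exist $\theta\in(0,\frac12)$ and a bounded linear map $\mathcal G:\mathcal Y\to\mathcal X$ such that $\mathcal L\mathcal Gf=f$ in the sense of distributions on $\R^n\times(-1,0)$.
\end{lemma}

\begin{proof}
Let $E$ be the Banach space of $\psi\in C^1(\R^n;\R^2)$ with finite norm
\[
\|\psi\|_E=\sup\big(\la y\ra^{-1/2}|\psi|+\la y\ra^{1/2}|\nabla\psi|\big).
\]
For $-1\le t\le-\frac14$ we have $|B\cdot\nabla\psi+C\psi|\lesssim\la y\ra^{-3/2}\|\psi\|_E$. By Duhamel's formula and Lemma~\ref{heat}(i), the Cauchy problem for $\mathcal L$ on this time interval has a unique bounded $E$-valued mild solution, for data in $E$ and continuous sources of size $O(\la y\ra^{-1/2})$. Define $\mathcal T\psi=\phi(\cdot/2,-\frac14)$, where $\mathcal L\phi=0$ and $\phi(\cdot,-1)=\psi$.

\begin{claim}
The essential spectral radius of $\mathcal T$ on $E$ is at most $2^{-1/2}$.
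\end{claim}
\begin{claimproof}
Let $\mathcal T_0$ be the corresponding map for $B=C=0$. By Lemma~\ref{heat}(i), $\mathcal T-\mathcal T_0$ maps the unit ball of $E$ to a set which is bounded in $C^{1,1/2}$, and whose elements and their gradients are $O(\la y\ra^{-3/2})$. Hence $\mathcal T-\mathcal T_0$ is compact. Next,
\[
\mathcal T_0^j\psi(y)=\big(e^{(1-4^{-j})D\Delta}\psi\big)(2^{-j}y).
\]
The gradient of this function is bounded by
\[
C2^{-j}\la2^{-j}y\ra^{-1/2}\|\psi\|_E\le C2^{-j/2}\la y\ra^{-1/2}\|\psi\|_E .
\]
Thus $\mathcal T_0^j$ is within $C2^{-j/2}$ of the finite rank operator which sends $\psi$ to the constant $\mathcal T_0^j\psi(0)$. The claim follows.
\end{claimproof}

The spectrum of $\mathcal T$ outside the closed disk of radius $2^{-1/2}$ is therefore discrete. Choose $\theta\in(0,\frac12)$ so that it misses the circle of radius $2^{-\theta}$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the interior and the exterior of this circle.

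Let $\|f\|_{\mathcal Y}\le1$. For $-1\le t\le-\frac14$, the functions $f_j(y,t)=4^{-j}f(2^{-j}y,4^{-j}t)$ satisfy $|f_j|\lesssim2^{-j\theta}\la y\ra^{-1/2}$. Solve $\mathcal L\phi=f_j$ with zero data at $t=-1$, and set $g_j=\phi(\cdot/2,-\frac14)$. Then $\|g_j\|_E\lesssim2^{-j\theta}$. The sequence
\[
\psi_j=\sum_{0\le i<j}\mathcal T^{j-1-i}\Pi_-g_i-\sum_{i\ge j}\big(\mathcal T|_{\ran\Pi_+}\big)^{j-1-i}\Pi_+g_i
\]
satisfies $\psi_{j+1}=\mathcal T\psi_j+g_j$ and $\|\psi_j\|_E\lesssim2^{-j\theta}$.

Let $\phi=\mathcal Gf$ be the solution of $\mathcal L\phi=f$ with $\phi(\cdot,-1)=\psi_0$. By scale invariance, $\phi(2^{-j}\,\cdot,-4^{-j})=\psi_j$. The estimate for the Cauchy problem on each rescaled time interval gives $|\phi|+\rho|\nabla\phi|\lesssim\varpi$. It follows that
\[
|(\partial_t-D\Delta)\phi|\lesssim\frac\varpi{\rho\sqrt{-t}}\le(-t)^{\theta/2-1}.
\]
The right-hand side is integrable in time, so Duhamel's formula also gives $|\phi|\lesssim\la x\ra^{1/2}$.
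\end{proof}

\subsection{The Linearized Equation on $\Omega_R$}
Fix $\theta$ as in Lemma~\ref{inverse}. Let $0\le\zeta\le1$ be a smooth function which equals $1$ on $B_1$ and is supported in $B_2$, and write $\zeta_L=\zeta(\cdot/L)$. Define
\[
w^0=\zeta_Rw^s+(1-\zeta_R)c_R,\qquad c_R=-(2\alpha+2,\,2\alpha)\log R .
\]
By Definition~\ref{defprofile}, $|w^s-c_R|\lesssim1$ for $R\le|x|\le2R$. On $\Omega_R\setminus B_{R/8}$ we have $\rho\sim R$. Hence, throughout $\Omega_R\times[-1,0)$,
\begin{equation}\label{w0}
|\nabla w^0|\lesssim\rho^{-1},\qquad e^{w^0_1-w^0_2}\lesssim\rho^{-2}.
\end{equation}
Let $\mathcal L_R$ be the linearization of \eqref{logsys} at $w^0$. It agrees with $\mathcal L$ on $B_R$.

\begin{lemma}\label{inverseR}
For large $R$, the operator $\mathcal L_R$ has a right inverse $\mathcal G_R:\mathcal Y\to\mathcal X$ on $\Omega_R$ whose norm is bounded independently of $R$. Functions in its range satisfy the Neumann condition and belong to $W^{2,1}_{q,\mathrm{loc}}(\overline{\Omega_R}\times(-1,0))$ for every $q<\infty$.
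\end{lemma}

\begin{proof}
Let $\|f\|_{\mathcal Y}\le1$, and set $\phi_{in}=\mathcal G(\zeta_{R/4}f)$. Let $\phi_{out}$ solve
\[
(\partial_t-D\Delta)\phi_{out}=(1-\zeta_{R/4})f,\qquad \partial_\nu\phi_{out}=0,\qquad \phi_{out}(\cdot,-1)=0 .
\]
Since $D$ is triangular, the stated Sobolev regularity of both functions follows from scalar parabolic theory~\cite{LSU}, applied first to the second component. The source for $\phi_{out}$ is $O(R^{-1/2}(-t)^{\theta/2-3/4})$. By Lemma~\ref{heat}(ii), $|\phi_{out}|\lesssim R^{-1/2}$ and
\[
|\nabla\phi_{out}|\lesssim R^{-1/2}\int_{-1}^t(t-t')^{-1/2}(-t')^{\theta/2-3/4}\,dt'\lesssim R^{-1/2}(-t)^{\theta/2-1/4}.
\]
It follows that
\[
\mathcal Pf=\zeta_{R/2}\,\phi_{in}+(1-\zeta_{R/8})\,\phi_{out}
\]
satisfies $\|\mathcal Pf\|_{\mathcal X}\lesssim1$.

The difference $\mathcal L_R\mathcal Pf-f$ consists of commutators with the cutoffs and the lower order terms of $\mathcal L_R$ applied to $(1-\zeta_{R/8})\phi_{out}$. All these terms are continuous, are supported where $\rho\sim R$, and are $O(R^{-2}\varpi)$. Thus $\|\mathcal L_R\mathcal P-I\|_{\mathcal Y\to\mathcal Y}\lesssim R^{-1}$, and we take $\mathcal G_R=\mathcal P(\mathcal L_R\mathcal P)^{-1}$.
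\end{proof}

\subsection{The Nonlinear Equation}

\begin{proof}[Proof of Theorem~\ref{localthm}]
The function $w^0$ is constant near $\partial\Omega_R$. Hence $w=w^0+\phi$ solves \eqref{logsys} provided that
\begin{equation}\label{fp}
\phi=\mathcal G_R\big(\mathcal R+\mathcal Q(\phi)\big),
\end{equation}
where
\begin{align*}
\mathcal R&=D\Delta w^0+\mathcal N(w^0)-\partial_tw^0-(0,\lambda^2/\tau),\\
\mathcal Q(\phi)&=\mathcal N(w^0+\phi)-\mathcal N(w^0)-\mathcal N'(w^0)\phi .
\end{align*}
Using the equation for $w^s$, we obtain
\[
\mathcal R=\mathcal N(w^0)-\zeta_R\,\mathcal N(w^s)+D\big(2\nabla\zeta_R\cdot\nabla w^s+(\Delta\zeta_R)(w^s-c_R)\big)-(0,\lambda^2/\tau).
\]
Only the last term is present on $B_R$. Thus $|\mathcal R|\lesssim R^{-2}$ everywhere, and $\|\mathcal R\|_{\mathcal Y}\lesssim R^{-3/2}$.

On the ball $\|\phi\|_{\mathcal X}\le R^{-1}$ we have $|\phi|\lesssim R^{-1/2}$. For $\phi,\phi'$ in this ball, \eqref{w0} gives
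\[
|\mathcal Q(\phi)-\mathcal Q(\phi')|\lesssim R^{-1}\frac{\varpi^2}{\rho^2}\|\phi-\phi'\|_{\mathcal X}\le R^{-1}\frac\varpi{\rho\sqrt{-t}}\|\phi-\phi'\|_{\mathcal X}.
\]
For large $R$, the right-hand side of \eqref{fp} is therefore a contraction of this ball. Let $\phi$ be its fixed point. By Schauder estimates, applied to the two components in turn, $w=w^0+\phi$ is smooth on $\overline{\Omega_R}\times(-1,0)$.

Set $T=\lambda^2/2$ and
\[
(u,v)(x,t)=\big(\lambda^{-2\alpha-2}e^{w_1},\ \lambda^{-2\alpha}e^{w_2}\big)\Big(\frac{x-x_0}\lambda,\frac{t-T}{\lambda^2}\Big).
\]
This is a smooth positive solution of \eqref{KS} on $\overline\Omega\times[0,T)$. Since $\phi$ is bounded, Definition~\ref{defprofile} gives \eqref{twosided}. The estimate $|\phi(y\sqrt{-t},t)|\lesssim(-t)^{\theta/2}\la y\ra^{1/2}$ gives \eqref{convergence}.
\end{proof}

Applying Theorem~\ref{localthm} to the profiles of Theorems~\ref{slowthm} and~\ref{superthm} proves Theorem~\ref{main}.

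\appendix

\section{Auxiliary Linear Estimates}

\subsection{Estimates for $\mathcal S_c$}

\begin{lemma}\label{Slemma}
Suppose that $0<c_0\le c\le c_1$, $0<b\le1$, $0\le\vartheta\le1$, and $\vartheta<c_0/4$. If $|F(s)|\le(b/(b+s))^\vartheta$, then
\[
|\la F\ra_c|\lesssim b^\vartheta,\qquad |\mathcal S_cF(s)|\lesssim\min\Big\{1,\frac{b^\vartheta}{b+s}\Big\},
\]
with constants depending only on $c_0,c_1,\vartheta$. If in addition $F=O(s^{-1/2})$ as $s\to\infty$, then $s\,\mathcal S_cF(s)=\la F\ra_c+O(s^{-1/2})$.
\end{lemma}

\begin{proof}
Write $M=M_c$. By definition, $\int_0^\infty M\,dt/t\sim1$ and
\begin{equation}\label{Mbounds}
\frac{M(t)}{M(s)}\lesssim\Big(\frac ts\Big)^{c_0/4}\quad(t\le s\le1),\qquad
\frac{M(t)}{M(s)}\lesssim e^{-(t-s)/8}\quad(1\le s\le t).
\end{equation}
Since $|F(t)|\le b^\vartheta t^{-\vartheta}$, the bound on $\la F\ra_c$ follows. For $t\le s\le1$,
\[
|F(t)-\la F\ra_c|\lesssim\Big(\frac b{b+s}\Big)^\vartheta\Big(\frac st\Big)^\vartheta .
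\]
Hence $|\mathcal S_cF(s)|\lesssim(b/(b+s))^\vartheta$ for $s\le1$. For $s\ge1$, we use
\[
\mathcal S_cF(s)=\frac1{4M(s)}\int_s^\infty\big(\la F\ra_c-F\big)M\,\frac{dt}t,
\]
which gives $|\mathcal S_cF(s)|\lesssim b^\vartheta/s$. These two bounds imply the stated one.

If $F=O(s^{-1/2})$, its contribution to the last formula is $O(s^{-3/2})$. Moreover $M(s)=\int_s^\infty(t-c)M\,\frac{dt}{4t}$, so
\[
s\int_s^\infty M\,\frac{dt}{4t}-M(s)=\int_s^\infty(s-t+c)M\,\frac{dt}{4t}=O\big(M(s)/s\big).
\]
This proves the final assertion.
\end{proof}

\subsection{Estimates for $e^{tD\Delta}$}

\begin{lemma}\label{heat}
Let $0<t\le1$.
\begin{itemize}
\item[(i)] On $\R^n$, if $|f|\le\la x\ra^l$ with $l\in\R$, then $|\nabla^je^{tD\Delta}f|\lesssim t^{-j/2}\la x\ra^l$ for $j=0,1,2$.
\item[(ii)] On $\Omega_R$ with Neumann conditions, $\|\nabla^je^{tD\Delta}f\|_\infty\lesssim t^{-j/2}\|f\|_\infty$ for $j=0,1$ and continuous $f$, uniformly for large $R$.
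\end{itemize}
\end{lemma}

\begin{proof}
On $\R^n$ the kernel is $t^{-n/2}\Gamma(x/\sqrt t)$, where $\widehat\Gamma(\xi)=e^{-|\xi|^2D}$. The eigenvalues of $D$ are positive, so $\Gamma$ is a Schwartz function. This gives (i).

For (ii), the diagonal entries of $e^{tD\Delta}$ are $e^{t\Delta}$ and $e^{t\Delta/\tau}$, and the remaining nonzero entry is
\[
-\chi\int_0^t\Delta e^{(t-t'+t'/\tau)\Delta}\,dt' .
\]
Here $t-t'+t'/\tau\sim t$. The Neumann heat semigroup on $C(\overline\Omega)$ is analytic and satisfies
\[
\|e^{t\Delta}\|+t^{1/2}\|\nabla e^{t\Delta}\|+t\|\Delta e^{t\Delta}\|\le C
\]
on bounded time intervals~\cite[Chapter 3]{Lu}. By scaling, the same bound holds on $\Omega_R$ with a constant independent of $R$. Part (ii) follows from the semigroup property.
\end{proof}

\end{document}
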